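\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sN}{\mathsf{N}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Large-data modified scattering beyond the Coulomb threshold]{Large-data modified scattering for the Hartree equation beyond the Coulomb threshold}
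\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional repulsive Hartree equation with interaction $|x|^{-\alpha}$, for data of arbitrary size and without symmetry. The large-data theory rests on the pseudo-conformal law, which is critical for modified scattering at the Coulomb exponent $\alpha=1$ and for scattering in the weighted energy space at $\alpha=4/3$. We show that the growth permitted by this law can be lowered by an absolute power of time, and we cross both thresholds. The main result is that every solution with finite energy and variance has modified scattering when $\alpha$ lies in an interval below $1$ that does not depend on the data. At $\alpha=1$ we obtain a polynomial convergence rate, the free decay rate in $L^p$ for $p$ near $2$, and a power improvement of the Illner--Rein--Perthame estimate for Vlasov--Poisson. The proof uses optimal transport maps as virial multipliers to control the potential energy at small scales, uniformly in Planck's constant, and then iterates over dyadic times.
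\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We consider large solutions of the repulsive Hartree equation in three spatial dimensions,
\begin{equation}\label{eq:hartree}
 i\partial_tu+\tfrac12\Delta u=\phi u,\qquad \phi=V_\alpha*|u|^2,\qquad V_\alpha(x)=\lambda|x|^{-\alpha},\quad\lambda>0,
\end{equation}
together with its classical counterpart, the Vlasov--Riesz equation for $f\geq0$,
\begin{equation}\label{eq:vlasov}
 \partial_tf+v\cdot\nabla_xf-\nabla_x\phi\cdot\nabla_vf=0,\qquad \phi=V_\alpha*\rho_f,\qquad \rho_f=\int_{\R^3}f\,dv .
\end{equation}
For $\alpha=1$ these are the Schr\"odinger--Poisson and Vlasov--Poisson systems. The data for \eqref{eq:hartree} belong to
\[
 \Sigma:=\{u_0\in H^1(\R^3):xu_0\in L^2(\R^3)\}.
\]
For $0<\alpha<2$, each $u_0\in\Sigma$ generates a unique global solution $u\in C(\R;\Sigma)$ \cite{GV80,Caz}. It conserves mass and energy. With the Galilean vector field $G=x+it\nabla$, it also obeys the pseudo-conformal law
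\begin{equation}\label{eq:pc}
 \frac{d}{dt}\Big(t^{\alpha-2}\|Gu\|_{L^2}^2+t^\alpha\int\phi|u|^2dx\Big)=-(2-\alpha)\,t^{\alpha-3}\|Gu\|_{L^2}^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:classical}
 \|Gu(t)\|_{L^2}^2\les t^{2-\alpha},\qquad t\geq1 .
\end{equation}
The same holds for \eqref{eq:vlasov}, with $\iint|x-tv|^2f\,dxdv$ in place of $\|Gu\|_{L^2}^2$.

\subsection{Physical origin}
Equation \eqref{eq:hartree} is the mean-field description of a condensate of mutually repelling bosons, and \eqref{eq:vlasov} describes a collisionless gas with the same interaction. Exchanging their sources gives the Vlasov--Hartree model of Bose--Fermi mixtures \cite{CMP}. Huang and Xie \cite{HX} determined the dynamics of that model near vacuum on both sides of $\alpha=1$. They then showed in \cite{HX26} that the long-range corrections of all three models have a common origin. Our question is whether this long-range picture remains valid far from vacuum.

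\subsection{Asymptotic regimes and the pseudo-conformal barrier}
Along the rays $x=ty$, the profile
\begin{equation}\label{eq:g}
 g(t,y):=t^{3/2}e^{-it|y|^2/2}u(t,ty)
\end{equation}
satisfies $\|\nabla g\|_{L^2}=\|Gu\|_{L^2}$ and
\begin{equation}\label{eq:g_pde}
 i\partial_tg+\frac1{2t^2}\Delta g=t^{-\alpha}\varphi g,\qquad \varphi=V_\alpha*|g|^2 .
\end{equation}
If $|g|^2$ converges, the potential contributes a phase proportional to
\[
 \Lambda_\alpha(t):=\int_1^t\tau^{-\alpha}d\tau .
\]
This factor is bounded for $\alpha>1$, logarithmic for $\alpha=1$, and of size $t^{1-\alpha}$ for $\alpha<1$.

For large data the Coulomb exponent is a threshold for a second reason. If $g(t)$ has frequency $t^b$, it varies on the scale $t^{-b}$ and still has a distance $t^{b-1}$ to travel. Its modulus is therefore frozen only when $b<1/2$. Since \eqref{eq:classical} allows $b=1-\alpha/2$, this estimate is borderline at $\alpha=1$ and misses by a power of $t$ for every $\alpha<1$.

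There is a similar barrier in the short-range regime. The scaling-critical size of $\|Gu\|_{L^2}^2$ is $t^{\alpha/2}$, and \eqref{eq:classical} stays below it only for $\alpha>4/3$.

\subsection{Main results}
In all four theorems, $\delta\in(0,\frac1{2000}]$ is the same absolute constant. The long-range case is the central one.

\begin{theorem}[Long-range modified scattering]\label{thm:long}
Let $1-\delta<\alpha<1$. There exist $\delta_0>0$ and $p_0>2$, depending only on $\alpha$, with the following property. For every $\lambda>0$ and every $u_0\in\Sigma$ there is $h_\infty\in L^2\cap L^{p_0}$ such that, with
\[
 \phi_\infty:=V_\alpha*|h_\infty|^2,
\]
the solution of \eqref{eq:hartree} satisfies, for $t\geq1$,
\begin{equation}\label{eq:asy}
 u(t,x)=t^{-3/2}e^{i|x|^2/(2t)}e^{-i\Lambda_\alpha(t)\phi_\infty(x/t)}h_\infty\Big(\frac xt\Big)+\mathcal O_{L^2_x}(t^{-\delta_0}),
\end{equation}
and
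\begin{equation}\label{eq:decay}
 \|u(t)\|_{L^p}\les t^{-3(\frac12-\frac1p)},\qquad 2\leq p\leq p_0 .
\end{equation}
The implicit constants depend only on $\alpha$, $\lambda$ and $\|u_0\|_\Sigma$.
\end{theorem}

The rate in \eqref{eq:decay} is that of the free flow. At the Coulomb exponent, convergence without a rate was recently proved by Xie \cite{Xie}. Our argument adds a rate and sharp decay.

\begin{theorem}[Quantitative Coulomb modified scattering]\label{thm:coulomb}
For $\alpha=1$, the conclusions of Theorem \ref{thm:long} hold with $\Lambda_1(t)=\log t$.
\end{theorem}

For $\alpha>1$ no phase correction is needed, and the issue is convergence in the space of the data.

\begin{theorem}[Short-range scattering in $\Sigma$]\label{thm:short}
Let $\frac43-\frac23\delta<\alpha\leq\frac43$. For every $\lambda>0$ and every $u_0\in\Sigma$ there is $u_+\in\Sigma$ such that
\[
 \|e^{-it\Delta/2}u(t)-u_+\|_\Sigma\les t^{1-\alpha},\qquad t\geq1 .
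\]
Moreover, \eqref{eq:decay} holds for $2\leq p\leq6$.
\end{theorem}

All three results follow from the fact that \eqref{eq:classical} is not sharp.

\begin{theorem}[Improved pseudo-conformal estimate]\label{thm:pc}
Let $1-\frac1{2000}\leq\alpha\leq\frac32$. There is an absolute constant $C$ such that every solution of \eqref{eq:hartree} with data in $\Sigma$ satisfies
\begin{equation}\label{eq:improved}
 \|Gu(t)\|_{L^2}^2\leq C\,t^{2-\alpha-\delta}\Big(\|Gu\|_{L^2}^2+\int\phi|u|^2dx\Big)\Big|_{t=1},\qquad t\geq1 .
\end{equation}
Every global smooth solution of \eqref{eq:vlasov}, compactly supported on bounded time intervals, satisfies the same inequality with $\iint|x-tv|^2f\,dxdv$ and $\rho_f$ in place of $\|Gu\|_{L^2}^2$ and $|u|^2$.
\end{theorem}

For Vlasov--Poisson, all data $0\leq f_0\in C_c^\infty$ generate such solutions \cite{Pf}. The standard inequality $\rho_f^{5/3}\les\|f\|_{L^\infty}^{2/3}\int|v-x/t|^2f\,dv$ then gives
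\begin{equation}\label{eq:VP}
 \iint|x-tv|^2f\,dxdv\les t^{1-\delta},\qquad \|\rho_f(t)\|_{L^{5/3}}\les t^{-\frac35(1+\delta)} .
\end{equation}

\begin{remark}
The constant $\delta$ is effective but very small, and we have not computed it. Thus Theorem \ref{thm:long} does not cover the whole range $\frac12<\alpha<1$ in which \eqref{eq:asy} is known for small data. We also do not obtain the decay $t^{-3/2}$ in $L^\infty$. Finally, Lemma \ref{lem:stress} uses that the density repels itself, so the purely cross-coupled system of \cite{HX} is not covered.
\end{remark}

\subsection{Previous work on Hartree and Vlasov--Poisson}
For small data, modified scattering for \eqref{eq:hartree} is known at $\alpha=1$ \cite{HN98,KP,PX}, for $\frac12<\alpha<1$ \cite{HN01,Nak}, and for $0<\alpha\leq\frac12$ \cite{HX26}. Ginibre and Velo \cite{GV00} constructed solutions with large prescribed asymptotic states. That construction does not describe the solution arising from given initial data.

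For large data in $\Sigma$, Hayashi and Tsutsumi \cite{HT} proved scattering in $L^2$ for $\alpha>1$ and in $\Sigma$ for $\alpha>4/3$. Masaki \cite{Mas} obtained scattering under an assumed bound on a critical weighted norm. At $\alpha=1$, the decay estimates of Hayashi and Ozawa \cite{HO} give half of the free exponent for $2\leq p\leq6$, and Hirata \cite{Hir} proved weak convergence of a phase-corrected profile.

The closest work is that of Xie \cite{Xie}, who established large-data modified scattering at $\alpha=1$. Her proof uses the bound $\int_1^\infty t^{-2}\|Gu\|_{L^2}^2dt<\infty$, which \eqref{eq:pc} supplies for $\alpha\geq1$ and for no smaller exponent. To our knowledge, Theorem \ref{thm:long} is the first modified scattering result for arbitrary large data for \eqref{eq:hartree} with $\alpha<1$.

For Vlasov--Poisson, the small-data asymptotics are described in \cite{IPWW}. Estimate \eqref{eq:VP} with $\delta=0$ is due to Illner and Rein \cite{IR} and to Perthame \cite{Per}. Cavanagh \cite{Cav} proved its analogue for Vlasov--Hartree.

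\subsection{Ideas of the proof}
The monotone quantity in \eqref{eq:pc} loses energy at a rate proportional to its kinetic part. It converges at a power rate if the potential energy still to be released is also controlled by the kinetic part. The obstruction is potential energy stored at small scales.

\medskip
\paragraph{\bf Transport maps as multipliers}
A concentrated repulsive cloud should explode, and we detect this with a virial identity. The interaction Morawetz multiplier of \cite{CKSTT} is borderline for densities concentrated near curves, and these are exactly the critical configurations at $\alpha=1$. We use instead the Brenier map that sends the mollified density to a uniform ball. By the Monge--Amp\`ere equation, its derivative has \emph{two} large eigenvalues on each cube that is heavier than a set of dimension nearly two would allow. The repulsive stress of a cube has a definite component transverse to any line, so it pairs with these two directions. This handles the scales above a power of Planck's constant, and Sobolev's inequality handles the rest.

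Testing a positive stress tensor against a Brenier map is the idea behind Serre's compensated integrability \cite{Ser18,Ser19}. Here the map acts in space only, and it is localized and mollified.

\medskip
\paragraph{\bf Iteration in time}
We attach to each point the radius below which the interaction is strong, in the spirit of the critical radius function of \cite{Shen}. We apply the local estimate at that radius and sum over space. The result is a recursion between dyadic time intervals, which closes by Widman's hole-filling device \cite{Wid}.

\medskip
\paragraph{\bf Scattering}
For $\alpha>1-\delta$, estimate \eqref{eq:improved} gives $b<1/2$, and $|g|^2$ stays bounded in some $L^q$ with $q>1$. Following Tsutsumi and Yajima \cite{TY}, we pair the profile with its value at an earlier time. We truncate the amplitude of the test function as in Xie's argument \cite{Xie}.

\subsection{Organization of the paper}
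Section \ref{sec:prelim} writes both equations as one system of balance laws and recalls the facts on transport that we need. Section \ref{sec:local} proves the local estimate, and Section \ref{sec:global} deduces Theorem \ref{thm:pc}. Theorems \ref{thm:long} and \ref{thm:coulomb} are proved in Section \ref{sec:scattering}, and Theorem \ref{thm:short} in Section \ref{sec:short}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Replacing $u$ by $\sqrt\lambda\,u$ and $f$ by $\lambda f$, we assume $\lambda=1$. Throughout, $1-\frac1{2000}\leq\alpha\leq\frac32$. In Sections \ref{sec:local} and \ref{sec:global}, all constants are uniform in $\alpha$.

We write $B_r=B(0,r)$, $\la y\ra=(1+|y|^2)^{1/2}$, and $m(E)=\int_Em\,dy$ for a density $m$. In integrals involving two points $y,y'$, we put $z=y-y'$, $m=m(y)$ and $m'=m(y')$, and we omit Lebesgue measure. Inequalities between symmetric matrices are meant in the sense of quadratic forms. The operators $P_N$, $N=1,2,4,\dots$, are inhomogeneous Littlewood--Paley projections.

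\subsection{The rescaled balance laws}
Let $s=1/t\in(0,1]$. For \eqref{eq:hartree}, set
\[
 m=|g|^2,\qquad j=\Im(g\nabla\bar g),\qquad \Theta=\Re(\nabla g\otimes\nabla\bar g),\qquad\hbar=1 .
\]
For \eqref{eq:vlasov}, set
\[
 (m,j,\Theta)=\int_{\R^3}(1,p,p\otimes p)\,f(t,ty,y-sp)\,dp,\qquad\hbar=0 .
\]
In both cases the local laws of mass and momentum read
\begin{equation}\label{eq:balance}
 \partial_sm+\nabla\cdot j=0,\qquad
 \partial_sj+\nabla\cdot\Theta=\frac{\hbar^2}4\nabla\Delta m+c(s)\,m\,\cE,\qquad
 \cE=\alpha\int\frac{z}{|z|^{\alpha+2}}\,m',
\end{equation}
with $c(s)=s^{\alpha-2}$. Moreover,
\begin{equation}\label{eq:positive}
 m\geq0,\qquad\Theta\geq0,\qquad j\otimes j\leq m\Theta,\qquad \hbar^2|\nabla\sqrt m|^2\leq\tr\Theta,
\end{equation}
where the last condition is void if $\hbar=0$. With
\[
 K(s):=\frac12\int\tr\Theta,\qquad U(s):=\frac12\iint\frac{mm'}{|z|^\alpha},\qquad \cH(s):=s^{2-\alpha}K(s)+U(s),
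\]
the pseudo-conformal law becomes
\begin{equation}\label{eq:H}
 \cH'(s)=(2-\alpha)s^{1-\alpha}K(s).
\end{equation}
Theorem \ref{thm:pc} is the estimate
\begin{equation}\label{eq:goal}
 s^{2-\alpha}K(s)\les s^\delta\,\cH(1),\qquad 0<s\leq1 .
\end{equation}

We call a solution of \eqref{eq:balance}--\eqref{eq:positive} \emph{regular} if $m\not\equiv0$ and $(m,j,\Theta)$ is smooth in $s$ with values in the Schwartz class. It suffices to prove \eqref{eq:goal} for regular solutions satisfying \eqref{eq:H}. Indeed, the Hartree flow preserves the Schwartz class and is continuous on $H^1$. We may thus approximate $u(1)$ in $\Sigma$ and use the lower semicontinuity of $\|Gu(t)\|_{L^2}$.

\subsection{Optimal transport and semiconvexity}
We use the following standard results; see \cite[Chapter 2]{Vil}, \cite[Theorem 4.4]{McC} and \cite[Theorem 8.2.1]{AGS}, respectively.

\begin{lemma}\label{lem:OT}
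The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\nu_1,\nu_2$ be compactly supported measures on $\R^3$ of equal finite mass. Some coupling $\pi$ of $\nu_1$ and $\nu_2$ maximizes $\int x\cdot p\,d\pi$. Its support lies in $\{p\in\partial\Phi(x)\}$ for a convex function $\Phi:\R^3\to\R$ that is a supremum of affine functions with slopes in $\operatorname{supp}\nu_2$.
\item If $\psi$ is convex and $\nabla\psi$ pushes an integrable density $n_1$ forward to a density $n_2$, then $n_1=n_2(\nabla\psi)\det\nabla^2_{ac}\psi$ almost everywhere on $\{n_1>0\}$. Here $\nabla^2_{ac}\psi$ is the absolutely continuous part of the Hessian.
\item For a regular solution on a compact interval, there is a measure $\mathbb P$ on absolutely continuous curves $Y$ solving $\dot Y=(j/m)(s,Y)$ whose image under $Y\mapsto Y(s)$ is $m(s)$ for each $s$.
\end{enumerate}
\end{lemma}

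We also need a fact about functions of one variable. Suppose that $\cC$ is touched from below at each $s$ by a smooth function $\cC_s$, and that the second derivatives of these functions are uniformly bounded. Then $\cC$ is semiconvex. Hence $\cC''$ is a measure with nonnegative singular part, and $\cC$ has a second-order Taylor expansion at almost every $s$. At such points,
\begin{equation}\label{eq:touch}
 \cC'(s)=\cC_s'(s),\qquad \cC''_{ac}(s)\geq\cC_s''(s).
\end{equation}

\section{A local nonconcentration estimate}\label{sec:local}
In this section we show that little potential energy is stored at small scales, on average in time. Implicit constants may depend on the number $A$ below. They do not depend on $\hbar$ or on the time intervals.

\begin{proposition}\label{prop:local}
Let $\hbar\geq0$, $0<\tau\leq1$ and $A\geq1$. Let $I\subset J$ be compact intervals such that $J$ contains the $\tau$-neighborhood of $I$. Consider a regular solution of \eqref{eq:balance}--\eqref{eq:positive} on $J$ with
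\begin{equation}\label{eq:normal}
 A^{-1}\leq c(s)\leq A,\qquad \int\la y\ra^{-1-\alpha}m(s,y)\,dy\leq A,\qquad s\in J .
\end{equation}
Set
\[
 \cZ:=\int_J\Big(m(B_{10})+\iint_{B_{10}\times B_{10}}\frac{mm'}{|z|^\alpha}+\tau^{-2}\int_{B_{10}}\tr\Theta\Big)ds .
\]
Then, with $\theta=\frac1{1000}$,
\begin{equation}\label{eq:local}
 \int_I\iint_{B_1\times B_1,\ |z|\leq\ell}\frac{mm'}{|z|^\alpha}\,ds\les\ell^\theta\cZ,\qquad0<\ell\leq1 .
\end{equation}
\end{proposition}

For dyadic $\ell\leq1$, let $\cD_\ell$ be the family of dyadic cubes of side $\ell$ that meet $B_1$. For $Q\in\cD_\ell$ with center $y_Q$, put $Q^*=B(y_Q,4\ell)$, so that $Q^*\subset B_6$. Fix $D=\frac{39}{20}$. We call $Q$ \emph{heavy} at time $s$ if
\[
 m(s,Q^*)>A_1\ell^D,
\]
and \emph{light} otherwise. By \eqref{eq:normal}, we can choose $A_1=A_1(A)\geq1$ so that all cubes in $\cD_1$ are light at all times.

\subsection{The transverse stress}
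Let $\mu=\mathbf 1_{B_1}m$ and define
\[
 S(Q):=\min_{|e|=1}\iint_{Q\times Q}\frac{|z\times e|^2}{|z|^{\alpha+2}}\,\mu\mu' .
\]

\begin{lemma}\label{lem:stress}
Let $Q\in\cD_\ell$. If $\alpha\geq1$, then $\mu(Q)^2\les\ell^\alpha S(Q)$. If $\alpha<1$, then for every $0<a\leq\ell$,
\begin{equation}\label{eq:stress}
 \frac{\mu(Q)^2}\ell\les a^{\alpha-1}S(Q)+\iint_{Q\times Q}\frac{a^2}{(a^2+|z|^2)^{3/2}}\,\mu\mu' .
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $e$, consider
\[
 k_a(z):=\partial_e^2\sqrt{a^2+|z|^2}=\frac{a^2+|z\times e|^2}{(a^2+|z|^2)^{3/2}}
 =\frac1{2\sqrt\pi}\int_0^\infty e^{-\beta a^2}\big(-\partial_e^2e^{-\beta|z|^2}\big)\frac{d\beta}{\beta^{3/2}} .
\]
Each kernel $-\partial_e^2e^{-\beta|z|^2}$ has a nonnegative Fourier transform. It is at least $\beta$ when $\beta|z|^2\leq\frac1{10}$. Discarding the range $\beta>(30\ell^2)^{-1}$, we find
\[
 \iint_{Q\times Q}k_a\,\mu\mu'\gtrsim\frac{\mu(Q)^2}\ell,\qquad 0<a\leq\ell .
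\]
For $\alpha<1$, we conclude with $(a^2+|z|^2)^{3/2}\geq a^{1-\alpha}|z|^{\alpha+2}$. For $\alpha\geq1$, we let $a\to0$, using $k_a\leq|z|^{-1}$, and note that $|z|^{-3}\les\ell^{\alpha-1}|z|^{-\alpha-2}$ on $Q\times Q$.
\end{proof}

\subsection{The transport virial}
The next lemma controls the transverse stress inside a heavy cube that has a light ancestor.

\begin{lemma}\label{lem:virial}
Let $\ell,\sigma,\rho$ be dyadic, with $\ell\leq\sigma\leq\rho/8$, $\rho\leq1$ and $\hbar^2\rho\leq\sigma^3$. Let $E(s)$ be the union of the heavy cubes of $\cD_\sigma$ that lie in a light cube of $\cD_\rho$. Then
\[
 \int_I\ \sum_{Q\in\cD_\ell,\ Q\subset E(s)}S(Q)\,ds\les\Big(\frac\sigma\rho\Big)^{1/40}\cZ .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the functional.}
Fix a smooth radial probability density $\eta$ supported in $B_6$ and bounded below on $B_5$. A subscript $\sigma$ denotes convolution with $\sigma^{-3}\eta(\cdot/\sigma)$. Put $A_2=2A_1+250$ and
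\[
 \widetilde m:=m_\sigma+\la y/A_2\ra^{-4},\qquad w:=j_\sigma/\widetilde m,\qquad \Pi:=\Theta_\sigma-\widetilde m\,w\otimes w .
\]
The field $w$ is smooth, and it is bounded together with its derivatives. The total mass $\widetilde M$ of $\widetilde m$ is constant and exceeds $A_2$. By \eqref{eq:positive} and Cauchy--Schwarz, $\Pi\geq0$. From \eqref{eq:balance},
\begin{equation}\label{eq:euler}
 \partial_s\widetilde m+\nabla\cdot(\widetilde mw)=0,\qquad
 \widetilde m(\partial_sw+w\cdot\nabla w)=-\nabla\cdot\Pi+\frac{\hbar^2}4\nabla\Delta m_\sigma+c\,(m\cE)_\sigma .
\end{equation}

Fix a smooth function $\chi$ on $[0,\infty)$ that equals $1$ on $[0,2]$, is positive on $[0,3)$, vanishes on $[3,\infty)$, and satisfies $(r\chi)'\neq0$ almost everywhere on $(0,3)$. For $R\in\cD_\rho$, set
\[
 \Xi(y):=(y-y_R)\,\chi(|y-y_R|/\rho).
\]
Let $\nu$ be the uniform measure on $B_\rho$ of mass $A_2\rho^D$. Define
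\[
 \cC^R(s):=\max_\pi\int\Xi(y)\cdot p\,d\pi(y,p),
\]
where $\pi$ ranges over the couplings of $\widetilde m(s)$ with $\nu+(\widetilde M-A_2\rho^D)\delta_{p=0}$.

Apply Lemma \ref{lem:OT}(i) to the image of $\widetilde m(s)$ under $\Xi$, and lift the coupling to $\widetilde m(s)$. This gives a maximizer $\pi$ and a convex function $\Phi$ with $p\in\partial\Phi(\Xi(y))$ on the support of $\pi$. The function $\psi:=\Phi\circ\Xi$ is a supremum of functions $p\cdot\Xi+\text{const}$ with $|p|\leq\rho$. Since $|\nabla\Xi|\les1$ and $|\nabla^2\Xi|\les\rho^{-1}$,
\begin{equation}\label{eq:psi}
 |\nabla\psi|\les\rho,\qquad\nabla^2\psi\geq-C,\qquad\psi\text{ is constant outside }B(y_R,3\rho).
\end{equation}
The map $\Xi$ is a local diffeomorphism near almost every point of $B(y_R,3\rho)$, and $\nabla\Xi=0$ outside this ball. Since $\Phi$ is differentiable almost everywhere,
\begin{equation}\label{eq:chain}
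 \nabla\Xi(y)^Tp=\nabla\psi(y)\qquad\pi\text{-almost everywhere}.
\end{equation}

\emph{Step 2: differentiation in time.}
Let $Y_h$ be the flow of $w$ from time $s$ to time $s+h$. It transports $\widetilde m(s)$ to $\widetilde m(s+h)$, so
\[
 \cC^R(s+h)\geq\int\Xi(Y_h(y))\cdot p\,d\pi,
\]
with equality at $h=0$. Hence $\cC^R$ is semiconvex. By \eqref{eq:touch} and \eqref{eq:chain}, for almost every $s$ we have $(\cC^R)'=\int\nabla\psi\cdot j_\sigma$ and
\[
 (\cC^R)''_{ac}\geq\int p\cdot\nabla^2\Xi(w,w)\,d\pi+\int\nabla\psi\cdot\widetilde m(\partial_sw+w\cdot\nabla w).
\]
Insert \eqref{eq:euler}, and integrate the term containing $\Pi$ by parts. Using \eqref{eq:psi}, $\Pi\geq0$, and $\widetilde m|w|^2+\tr\Pi=\tr\Theta_\sigma$, we obtain
\[
 (\cC^R)''_{ac}\geq-C\int_{R^*}\tr\Theta-C\hbar^2\rho\sigma^{-3}m(R^*)+c\int\nabla\psi_\sigma\cdot\cE\,m .
\]

Let $\cC=\sum_R\cC^R$, and let $b$ be the sum of the corresponding fields $\nabla\psi_\sigma$. These are supported in the balls $R^*$, which have bounded overlap. Thus $b$ is supported in $B_6$, $|b|\les1$, and $\nabla b\geq-C_1$. Since $\hbar^2\rho\leq\sigma^3$,
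\begin{equation}\label{eq:C2}
 |\cC'|\les\int_{B_{10}}|j|,\qquad
 \cC''_{ac}\geq c\int b\cdot\cE\,m-C\int_{B_{10}}(m+\tr\Theta).
\end{equation}
By \eqref{eq:normal}, the field generated by the mass outside $B_{10}$ is bounded on $B_6$. Symmetrizing the remaining part gives
\begin{equation}\label{eq:sym}
 \int b\cdot\cE\,m\geq\frac\alpha2\iint_{B_{10}\times B_{10}}\frac{(b(y)-b(y'))\cdot z}{|z|^{\alpha+2}}\,mm'-C\,m(B_{10}).
\end{equation}

\emph{Step 3: two large eigenvalues.}
Suppose that $R$ is light. Then
\[
 \widetilde m(\{\Xi\neq0\})\leq A_1\rho^D+36\pi\rho^3<\tfrac12A_2\rho^D .
\]
We claim that no point $y$ with $x=\Xi(y)\neq0$ is coupled to $p=0$. Otherwise, monotonicity of $\partial\Phi$ would give $x\cdot p\leq0$ for all $p\in\partial\Phi(0)$. The half ball $\{p\in B_\rho:x\cdot p>0\}$ would then be coupled only to $\{\Xi\neq0\}$, whose mass is too small. This proves the claim.

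On $B(y_R,2\rho)$, the function $\psi=\Phi(\cdot-y_R)$ is convex. By the claim, $\nabla\psi$ pushes the restriction of $\widetilde m$ to this ball forward to a measure bounded by $\nu$. Lemma \ref{lem:OT}(ii) gives
\[
 \det\nabla^2_{ac}\psi\gtrsim\rho^{3-D}\,\widetilde m\qquad\text{almost everywhere on }B(y_R,2\rho).
\]
Let $P\in\cD_\sigma$ be a heavy cube in $R$, and let $H_P$ be the average of $\nabla^2_{ac}\psi$ over $P$. On $P$ we have $\widetilde m\gtrsim\sigma^{D-3}$. By concavity of $\det^{1/3}$ on nonnegative matrices,
\[
 \det H_P\gtrsim(\rho/\sigma)^{3-D}.
\]
For $y\in P$, the function $\psi$ is convex on $B(y,6\sigma)$. Together with \eqref{eq:psi}, this gives
\[
 0\leq H_P\les\nabla^2\psi_\sigma(y)\les\rho/\sigma .
\]
Let $\lambda_1\geq\lambda_2\geq\lambda_3$ be the eigenvalues of $H_P$. It follows that
\[
 \lambda_2^2\geq\frac{\det H_P}{\lambda_1}\gtrsim(\rho/\sigma)^{2-D}=(\rho/\sigma)^{1/20}.
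\]
Let $e$ be a unit eigenvector for $\lambda_3$. The other summands of $b$ obey \eqref{eq:psi}, and $P$ is convex. After increasing $C_1$ if necessary, we therefore have
\begin{equation}\label{eq:gain}
 (b(y)-b(y'))\cdot z+C_1|z|^2\gtrsim(\rho/\sigma)^{1/40}|z\times e|^2,\qquad y,y'\in P .
\end{equation}

\emph{Step 4: integration in time.}
The left side of \eqref{eq:gain} is nonnegative for all $y,y'$. Hence \eqref{eq:C2}--\eqref{eq:gain} give, for some $c_0>0$ and almost every $s$,
\[
 c_0\Big(\frac\rho\sigma\Big)^{1/40}\sum_{Q\in\cD_\ell,\ Q\subset E(s)}S(Q)\leq\cC''_{ac}+C\int_{B_{10}}(m+\tr\Theta)+C\iint_{B_{10}\times B_{10}}\frac{mm'}{|z|^\alpha}.
\]
Integrate against a smooth cutoff $0\leq\zeta\leq1$ supported in $J$, with $\zeta=1$ on $I$ and $|\zeta'|\les\tau^{-1}$. Since the singular part of $\cC''$ is nonnegative and $|j|^2\leq m\tr\Theta$,
\[
 \int\zeta\,\cC''_{ac}\,ds\leq-\int\zeta'\cC'\,ds\les\tau^{-1}\int_J\int_{B_{10}}|j|\les\cZ .\qedhere
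\]
\end{proof}

\subsection{Summation over scales}
\begin{proof}[Proof of Proposition \ref{prop:local}]
Set
\[
 \sN(\ell):=\int_I\sum_{Q\in\cD_\ell}\mu(Q)^2\,ds .
\]
The left side of \eqref{eq:local} is always at most $\cZ$. For small $\ell$, it is also bounded by a constant times $\sum_{\ell'\leq2\ell}(\ell')^{-\alpha}\sN(\ell')$, where $\ell'$ is dyadic. It therefore suffices to prove
\begin{equation}\label{eq:N}
 \sN(\ell)\les\ell^{\alpha+\theta}\cZ
\end{equation}
for dyadic $\ell\leq\ell_1$, with $\ell_1=\ell_1(A)$ small.

We first claim that there are families $\mathcal F(s)\subset\cD_\ell$ such that
\begin{equation}\label{eq:split}
 \int_I\sum_{Q\in\mathcal F(s)}S(Q)\,ds\les\ell^{1/500}\cZ,\qquad
 \int_I\sum_{Q\notin\mathcal F(s)}\mu(Q)^2\,ds\les\ell^{39/25}\cZ .
\end{equation}
If $Q\in\cD_\ell$ lies in $P\in\cD_\sigma$, then H\"older's inequality, Sobolev's inequality on $P$, and \eqref{eq:positive} give
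\[
 m(Q)\leq\ell^2\|\sqrt m\|_{L^6(P)}^2\les\frac{\ell^2}{\hbar^2}\int_P\tr\Theta+\frac{\ell^2}{\sigma^2}\,m(P).
\]
Also $m(Q)\leq m(P)$, and $\sum_{Q\subset P}m(Q)^2\leq m(P)\max_{Q\subset P}m(Q)$. The cubes $Q$ that lie in light cubes of $\cD_\sigma$ thus contribute to $\sN(\ell)$ at most
\begin{equation}\label{eq:light}
 C\sigma^D\min\Big\{1,\frac{\ell^2}{\hbar^2}+\frac{\ell^2}{\sigma^2}\Big\}\cZ,
\end{equation}
where the minimum equals $1$ if $\hbar=0$.

If $\hbar\geq\ell^{1/5}$, take $\sigma=1$ and $\mathcal F=\emptyset$. Then \eqref{eq:light} is $\mathcal O(\ell^{8/5}\cZ)$, and \eqref{eq:split} holds.

Otherwise, let $L$ be the smallest dyadic number with $L\geq\max\{\ell^{1/2},\hbar^{2/5}\}$. Then $L\leq2\ell^{2/25}\leq\frac18$. Let $\mathcal F(s)$ consist of the cubes that lie in a heavy cube of side $L^2$. The ancestor of side $L$ of such a cube is either light, or heavy and contained in a light unit cube. We apply Lemma \ref{lem:virial} with $(\sigma,\rho)=(L^2,L)$ and with $(\sigma,\rho)=(L,1)$. Both choices are allowed because $\hbar^2\leq L^5$. As $L^{1/40}\les\ell^{1/500}$, this gives the first bound in \eqref{eq:split}.

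For the second bound, use \eqref{eq:light} with $\sigma=L^2$, and note that $\frac45D=\frac{39}{25}$. If $\hbar\leq\ell$, then $\sigma\les\ell^{4/5}$, which suffices. If $\hbar>\ell$, then $\sigma\simeq\hbar^{4/5}\geq\hbar$, and \eqref{eq:light} is bounded by $C\hbar^{39/25}(\ell/\hbar)^2\cZ\leq C\ell^{39/25}\cZ$. The claim follows.

For $1\leq\alpha\leq\frac32$, estimate \eqref{eq:N} is immediate from \eqref{eq:split} and Lemma \ref{lem:stress}.

For $\alpha<1$, we use \eqref{eq:stress} with $a=\ell^2$. Young's inequality on the grid of side $a$ gives
\[
 \sum_{Q\in\cD_\ell}\iint_{Q\times Q}\frac{a^2\mu\mu'}{(a^2+|z|^2)^{3/2}}
 \les\frac1a\Big(\sum_{n\in\mathbb Z^3,\ |n|\les\ell/a}\la n\ra^{-3}\Big)\sum_{Q'\in\cD_a}\mu(Q')^2 .
\]
Since $\frac1{500}-2(1-\alpha)\geq\theta$, we obtain
\[
 \frac{\sN(\ell)}\ell\les|\log\ell|\,\frac{\sN(\ell^2)}{\ell^2}+\ell^\theta\cZ .
\]
The quantity $\sN_*=\sup_{\ell\leq\ell_1}\ell^{-1-\theta}\sN(\ell)$ is finite because $m$ is bounded. It satisfies
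\[
 \sN_*\leq C\sN_*\sup_{\ell\leq\ell_1}\ell^\theta|\log\ell|+C\cZ .
\]
For $\ell_1$ small this gives $\sN_*\les\cZ$, which implies \eqref{eq:N}.
\end{proof}

\section{Decay of the rescaled kinetic energy}\label{sec:global}
We now prove \eqref{eq:goal} for a regular solution on $(0,1]$ that has $c(s)=s^{\alpha-2}$ and satisfies \eqref{eq:H}. Implicit constants in this section are absolute.

\subsection{The interaction radius}
Set
\[
 \Gamma(s,y,r):=\int\frac{m'}{(r+|z|)^{\alpha+1}} .
\]
This function decreases in $r$. For $\epsilon>0$, we may therefore define $r_\epsilon(s,y)>0$ as the unique solution of
\[
 r=\epsilon\,\Gamma(s,y,r).
\]
The radius $r_\epsilon$ is smooth and bounded. It increases with $\epsilon$, while $r_\epsilon/\epsilon$ decreases. For a function $d\geq0$ on $\R^3$, write
\[
 \cU[d](s):=\iint_{|z|\leq d(y)}\frac{mm'}{|z|^\alpha},\qquad X_\epsilon(s):=\frac1\epsilon\int r_\epsilon^2\,m .
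\]
Two pointwise bounds follow from the definition. First,
\begin{equation}\label{eq:r1}
 \frac{r_\epsilon^2}\epsilon\leq\int\frac{\min\{|z|,r_\epsilon\}}{|z|^{\alpha+1}}\,m',
\end{equation}
so that $X_\epsilon\leq2U$. Second, let $\varrho\geq r_\epsilon(s,y)$, $0<\ell\leq1$ and $d\geq0$. Then $\Gamma(s,y,\varrho)\leq\varrho/\epsilon$, and $\varrho+|z|\leq2|z|/\ell$ when $|z|>\ell\varrho$. Hence
\begin{equation}\label{eq:r2}
 \int\frac{\min\{|z|,d\}}{|z|^{\alpha+1}}\,m'\leq\int_{|z|\leq\ell\varrho}\frac{m'}{|z|^\alpha}+C\ell^{-3}\,\frac{\varrho\,d}\epsilon .
\end{equation}

\begin{lemma}\label{lem:radius}
The function $r_\epsilon$ is $1$-Lipschitz in $y$. If $J\subset(0,1]$ is a compact interval and $s_1,s_2\in J$, then
\begin{equation}\label{eq:transfer}
 \frac1\epsilon\int\sup_{s\in J}r_\epsilon(s,y)^2\,m(s_1,y)\,dy\les X_\epsilon(s_2)+\frac1\epsilon\Big(\int_J\sqrt K\,ds\Big)^2,
\end{equation}
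and
\begin{equation}\label{eq:release}
 U(s_1)-U(s_2)\les\cU[r_\epsilon](s_1)+X_\epsilon(s_1)+\frac1\epsilon\Big(\int_J\sqrt K\,ds\Big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $|\nabla_y\Gamma|\leq-\partial_r\Gamma$, implicit differentiation gives $|\nabla r_\epsilon|\leq1$. By the continuity equation,
\[
 |\partial_sr_\epsilon|\leq\epsilon|\partial_s\Gamma|\les\int\mathcal K(y,y')\,|j(y')|\,dy',\qquad
 \mathcal K(y,y'):=\frac{\epsilon}{(r_\epsilon(y)+|z|)^{\alpha+2}} .
\]
We have $\int\mathcal K(y,y')m'\leq\epsilon\Gamma/r_\epsilon=1$. The Lipschitz bound gives $\mathcal K(y,y')\simeq\mathcal K(y',y)$. Schur's test on $L^2(m)$ and \eqref{eq:positive} therefore yield
\begin{equation}\label{eq:dsr}
 \|\partial_sr_\epsilon\|_{L^2(m)}\les\|j/m\|_{L^2(m)}\les\sqrt K .
\end{equation}
Along the curves of Lemma \ref{lem:OT}(iii),
\[
 \sup_{s\in J}r_\epsilon(s,Y(s_1))\leq r_\epsilon(s_2,Y(s_2))+\int_J\big(|\partial_sr_\epsilon|(s,Y)+2|\dot Y|\big)ds .
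\]
Taking norms in $L^2(\mathbb P)$ and using \eqref{eq:dsr} proves \eqref{eq:transfer}.

Next, let $d=|Y(s_1)-Y(s_2)|$, so that $\|d\|_{L^2(\mathbb P)}\les\int_J\sqrt K\,ds$. Consider two curves with displacements $d,d'$ and with separation $z$ at time $s_1$. Their interaction decreases by at most
\[
 |z|^{-\alpha}-(|z|+d+d')^{-\alpha}\les\frac{\min\{|z|,d\}+\min\{|z|,d'\}}{|z|^{\alpha+1}} .
\]
Integrate over both curves, and apply \eqref{eq:r2} with $\ell=1$ and $\varrho=r_\epsilon$. Since $2r_\epsilon d\leq r_\epsilon^2+d^2$, this proves \eqref{eq:release}.
\end{proof}

\subsection{Localization on dyadic time intervals}
Let
\[
 s_n=2^{-n},\qquad\epsilon_n=s_n^\alpha,\qquad I_n=[s_{n+1},s_n],\qquad J_n=I_{n-1}\cup I_n\cup I_{n+1},
\]
and let $k\geq1$ be an integer to be chosen. Until it is chosen, implicit constants do not depend on $k$. For $n\geq0$, define
\[
 \kappa_n:=\int_{I_n}s^{1-\alpha}K\,ds,\qquad \sX_n:=X_{\epsilon_n}(s_n),\qquad \sY_n:=\frac1{|I_n|}\int_{I_n}\cU[r_{\epsilon_{n-k}}](s)\,ds .
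\]
By Cauchy--Schwarz, $\int_{I_n}\sqrt K\,ds\les\sqrt{\epsilon_n\kappa_n}$. For $n\geq k$, we also set
\[
 \varrho_n(y):=\sup_{s\in J_n}r_{\epsilon_{n-k}}(s,y),\qquad
 \sZ_n(\ell):=\frac1{|I_n|}\int_{I_n}\cU[\ell\varrho_n](s)\,ds,\qquad
 \bar\kappa_n:=\sum_{i=n-k}^{n+1}\kappa_i .
\]
The radius $\varrho_n$ is independent of time and $1$-Lipschitz. Applying \eqref{eq:transfer} on $[s_{n+2},s_{n-k}]$ gives
\begin{equation}\label{eq:varrho}
 \sup_{s\in J_n}\frac1{\epsilon_{n-k}}\int\varrho_n^2\,m(s)\les\sX_{n-k}+\bar\kappa_n .
\end{equation}

\begin{lemma}\label{lem:dyadic}
For $n\geq k$ and $0<\ell\leq10^{-3}$,
\begin{align}
 \sZ_n(\ell)&\les\ell^\theta\big(\sY_{n-1}+\sY_n+\sY_{n+1}+\sX_{n-k}+2^{k\alpha}\bar\kappa_n\big),\label{eq:Zn}\\
 \sY_n&\les\sZ_n(\ell)+\ell^{-3}(\sX_{n-k}+\bar\kappa_n),\label{eq:Yn}\\
 \sX_n&\les\sZ_n(\ell)+\ell^{-6}2^{-k\alpha}(\sX_{n-k}+\bar\kappa_n)+\kappa_n .\label{eq:Xn}
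\end{align}
\end{lemma}

\begin{proof}
Write $\epsilon=\epsilon_{n-k}$. Fix $y_0\in\R^3$, and put
\[
 L=L(y_0):=\varrho_n(y_0)/100,\qquad T:=(\epsilon s_n^{2-\alpha})^{1/2}=2^{k\alpha/2}s_n .
\]
The rescaled triple
\[
 \epsilon L^{1-\alpha}\Big(m,\ \frac TL\,j,\ \frac{T^2}{L^2}\,\Theta\Big)(Ts,\,y_0+Ly)
\]
solves \eqref{eq:balance}--\eqref{eq:positive} on $T^{-1}J_n$, with Planck constant $\hbar T/L^2$ and coefficient $(Ts/s_n)^{\alpha-2}\simeq1$. Since $\epsilon\,\Gamma(s,y_0,\varrho_n(y_0))\leq\varrho_n(y_0)$ on $J_n$, condition \eqref{eq:normal} holds with an absolute constant $A$.

Apply Proposition \ref{prop:local} with $I=T^{-1}I_n$, $\tau=\frac142^{-k\alpha/2}$, and $200\ell$ in place of $\ell$. In the original variables, with $B=B(y_0,L)$ and $B'=B(y_0,10L)$, the result is
\[
 \int_{I_n}\iint_{B\times B,\ |z|\leq200\ell L}\frac{mm'}{|z|^\alpha}\,ds
 \les\ell^\theta\int_{J_n}\Big(\frac{L^2}\epsilon m(B')+\iint_{B'\times B'}\frac{mm'}{|z|^\alpha}+2^{k\alpha}s_n^{2-\alpha}\int_{B'}\tr\Theta\Big)ds .
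\]
We integrate this inequality against $L(y_0)^{-3}dy_0$. The function $L$ is $\frac1{100}$-Lipschitz. A pair with $|z|\leq\ell\varrho_n(y)$ is therefore counted on the left for every $y_0\in B(y,L(y)/2)$. On the right, $L(y)\simeq L(y_0)$ on $B'$, and pairs in $B'\times B'$ satisfy $|z|\leq\varrho_n(y)$. With \eqref{eq:varrho}, we obtain
\[
 \sZ_n(\ell)\les\ell^\theta\Big(\frac1{|J_n|}\int_{J_n}\cU[\varrho_n]\,ds+\sX_{n-k}+2^{k\alpha}\bar\kappa_n\Big).
\]
On $I_i$ with $|i-n|\leq1$, we have $r_{\epsilon_{i-k}}/\epsilon_{i-k}\les\varrho_n/\epsilon$. Using \eqref{eq:r2} with $\ell=1$, $\varrho=r_{\epsilon_{i-k}}$ and $d=\varrho_n$, we get
\[
 \cU[\varrho_n]\leq\cU[r_{\epsilon_{i-k}}]+\frac C\epsilon\int\varrho_n^2\,m .
\]
This proves \eqref{eq:Zn}.

Estimate \eqref{eq:Yn} follows from \eqref{eq:r2} with $d=\varrho=\varrho_n$, and from \eqref{eq:varrho}.

Finally, let $s\in I_n$ and $r=r_{\epsilon_n}$. By \eqref{eq:r1} and \eqref{eq:r2},
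\[
 \frac{r^2}{\epsilon_n}\leq\int_{|z|\leq\ell\varrho_n}\frac{m'}{|z|^\alpha}+C\ell^{-3}\frac{\varrho_nr}\epsilon
 \leq\int_{|z|\leq\ell\varrho_n}\frac{m'}{|z|^\alpha}+\frac{r^2}{2\epsilon_n}+C\ell^{-6}2^{-k\alpha}\frac{\varrho_n^2}\epsilon .
\]
We absorb the middle term, integrate against $m$, and average over $I_n$. Since \eqref{eq:transfer} gives $\sX_n\les X_{\epsilon_n}(s)+\kappa_n$, this proves \eqref{eq:Xn}.
\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Theorem \ref{thm:pc}]
Write $\bar\sY_n=\sY_{n-1}+\sY_n+\sY_{n+1}$. Combining \eqref{eq:Zn} and \eqref{eq:Yn} with a small absolute value of $\ell$ gives
\[
 \sY_n\leq\tfrac1{10}\bar\sY_n+C_2\sX_{n-k}+C_k\bar\kappa_n,
\]
where $C_2\geq1$ is independent of $k$. Next we combine \eqref{eq:Zn} and \eqref{eq:Xn}, choosing first a smaller $\ell$ and then a large $k$, so that
\[
 10C_2\sX_n\leq\tfrac1{10}\bar\sY_n+C_2\sX_{n-k}+C_k\bar\kappa_n .
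\]
From now on $k$ is an absolute constant. The sequence $a_n:=\sY_n+10C_2\sX_n$ satisfies
\begin{equation}\label{eq:recursion}
 a_n\leq\tfrac15(a_{n-1}+a_n+a_{n+1}+a_{n-k})+C\bar\kappa_n,\qquad n\geq k .
\end{equation}

Let $H_n:=\sum_{i\geq n}\kappa_i$. By \eqref{eq:H} and \eqref{eq:r1}, we have $a_n+H_n\les\cH(1)$ for all $n$. Summing \eqref{eq:recursion} over finite ranges shows that $(a_n)$ is summable. Summing it over all indices at least $n$ then gives
\begin{equation}\label{eq:sum_a}
 \sum_{i\geq n}a_i\les\sum_{i=n-k}^{n-1}a_i+H_{n-k},\qquad n\geq k .
\end{equation}

We next bound $H_n$ in terms of $(a_n)$. Let $s\in I_n$ and $0<s'\leq s_{n+1}$. By the definition of $\cH$,
\[
 \cH(s)-\cH(s')+(s')^{2-\alpha}K(s')=s^{2-\alpha}K(s)+U(s)-U(s').
\]
Apply \eqref{eq:release} with $\epsilon=\epsilon_{n-k}$, use \eqref{eq:varrho}, and average over $s\in I_n$. Taking the supremum over $s'$ and using \eqref{eq:H}, we find
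\begin{equation}\label{eq:Hn}
 H_{n+1}+\sup_{s'\leq s_{n+1}}(s')^{2-\alpha}K(s')\les a_n+a_{n-k}+\bar\kappa_n+\sum_{i\geq n}2^{-(i-n)\alpha/2}\kappa_i .
\end{equation}

Set $S_n:=\sum_{i\geq n}(a_i+H_i)$. Summing \eqref{eq:Hn} and using \eqref{eq:sum_a} shows that $S_0\les\cH(1)$ and
\[
 S_n\leq C\sum_{i=n-k}^{n-1}(a_i+H_i)=C(S_{n-k}-S_n),\qquad n\geq k .
\]
Thus $S_n\leq\frac C{C+1}S_{n-k}$. It follows that $S_n\les2^{-\delta n}\cH(1)$ for an absolute constant $\delta\in(0,\frac1{2000}]$.

The right side of \eqref{eq:Hn} is $\mathcal O(S_{n-k})$, which proves \eqref{eq:goal} for $s\leq s_{k+1}$. For larger $s$, \eqref{eq:goal} follows from $\cH(s)\leq\cH(1)$.
\end{proof}

\section{Modified scattering in the long-range and Coulomb regimes}\label{sec:scattering}
Let $1-\delta<\alpha\leq1$ and $u_0\in\Sigma$. We return to the time variable $t$, and allow constants to depend on $\alpha$ and $\|u_0\|_\Sigma$. Theorem \ref{thm:pc} gives
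\begin{equation}\label{eq:sub}
 \|\nabla g(t)\|_{L^2}\les t^{\frac12-\gamma},\qquad\gamma:=\frac{\alpha+\delta-1}2>0 .
\end{equation}

\subsection{The density and the asymptotic field}
\begin{lemma}\label{lem:Lq}
Define $q>1$ by $3(1-\frac1q)=\gamma$. Then $\sup_{t\geq1}\|m(t)\|_{L^q}\les1$.
\end{lemma}

\begin{proof}
Let $N\geq2$. For $t\leq N^2$, estimate \eqref{eq:sub} gives
\[
 \|P_Nm(t)\|_{L^1}\les N^{-1}\|\nabla m(t)\|_{L^1}\les N^{-2\gamma}.
\]
Since $\partial_tm=-t^{-2}\nabla\cdot\Im(\bar g\nabla g)$, we also have
\[
 \int_{N^2}^\infty\|\partial_tP_Nm\|_{L^1}dt\les N\int_{N^2}^\infty t^{-\frac32-\gamma}dt\les N^{-2\gamma}.
\]
Hence $\|P_Nm(t)\|_{L^1}\les N^{-2\gamma}$ for all $t\geq1$. The same holds for $N=1$ by conservation of mass. Bernstein's inequality gives $\|P_Nm(t)\|_{L^q}\les N^{-\gamma}$, which is summable.
\end{proof}

By \eqref{eq:g}, this proves \eqref{eq:decay} with $p_0=2q$. The next lemma appears in \cite{Xie} for $\alpha=1$.

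\begin{lemma}\label{lem:field}
There is a real function $\phi_\infty\in L^2+L^\infty$ such that
\[
 \|\nabla\phi_\infty\|_{L^2}\les1,\qquad\|\varphi(t)-\phi_\infty\|_{L^2}\les t^{-1/4}.
\]
\end{lemma}

\begin{proof}
Since $2\leq\frac3{2-\alpha}\leq3$, the Hardy--Littlewood--Sobolev and Gagliardo--Nirenberg inequalities give
\[
 \|\partial_t\varphi\|_{L^2}\les t^{-2}\|\nabla g\|_{L^2}\|g\|_{L^{3/(2-\alpha)}}\les t^{-5/4}.
\]
As $\varphi(1)\in L^\infty$, this yields the limit and the rate. Moreover, since $\frac12<\alpha\leq1$,
\[
 \|\nabla\varphi\|_{L^2}^2\simeq\int|\xi|^{2\alpha-4}|\widehat m|^2d\xi\les\|m\|_{L^1}^2+\int|\xi|^{\alpha-3}|\widehat m|^2d\xi\les1+U .
\]
The right side is bounded by \eqref{eq:H}, and the bound passes to the limit.
\end{proof}

\subsection{Convergence of the profile}
\begin{proof}[Proof of Theorems \ref{thm:long} and \ref{thm:coulomb}]
Set $h(t):=e^{i\Lambda_\alpha(t)\phi_\infty}g(t)$. Fix $T\geq1$, put $A=T^{1/10}$, and define
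\[
 g_A:=g(T)\min\{1,A/|g(T)|\},\qquad w(t):=e^{-i(\Lambda_\alpha(t)-\Lambda_\alpha(T))\phi_\infty}g_A .
\]
Then $|g_A|\leq A$ and $|\nabla g_A|\leq|\nabla g(T)|$. By Lemma \ref{lem:Lq},
\begin{equation}\label{eq:trunc}
 \|g(T)-g_A\|_{L^2}^2\leq\int_{m>A^2}m(T)\les A^{-2(q-1)}.
\end{equation}
For $T\leq t\leq2T$, estimate \eqref{eq:sub} and Lemma \ref{lem:field} give
\[
 \|\nabla w(t)\|_{L^2}\les T^{\frac12-\gamma}+T^{1-\alpha}A\les T^{\frac12-\gamma}.
\]
Both $g$ and $w$ belong to $C_tH^1\cap C^1_tH^{-1}$, so their pairing can be differentiated. By \eqref{eq:g_pde},
\begin{align*}
 \Big|\frac d{dt}\la g,w\ra\Big|&\les t^{-2}\|\nabla g\|_{L^2}\|\nabla w\|_{L^2}+t^{-\alpha}A\,\|\varphi-\phi_\infty\|_{L^2}\|g\|_{L^2}\\
 &\les T^{-1-2\gamma}+T^{-\alpha-\frac3{20}}\les T^{-1-2\gamma}.
\end{align*}
Now $\la g(t),w(t)\ra=\la h(t),e^{i\Lambda_\alpha(T)\phi_\infty}g_A\ra$. Conservation of mass and \eqref{eq:trunc} therefore give, for $T\leq t\leq2T$,
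\[
 \|h(t)-h(T)\|_{L^2}^2=2\Re\la h(T)-h(t),h(T)\ra\les T^{-2\gamma}+T^{-(q-1)/10}.
\]
Summing over dyadic $T$, we obtain $h_\infty\in L^2$ with
\[
 \|h(t)-h_\infty\|_{L^2}\les t^{-\delta_0},\qquad\delta_0:=\min\Big\{\gamma,\frac{q-1}{20}\Big\}.
\]
By \eqref{eq:g}, this is \eqref{eq:asy}. Lemma \ref{lem:Lq} gives $h_\infty\in L^{p_0}$. Finally, $m(t)\to|h_\infty|^2$ in $L^1$, so $\varphi(t)\to V_\alpha*|h_\infty|^2$ in distributions. Hence $\phi_\infty=V_\alpha*|h_\infty|^2$.
\end{proof}

\section{The short-range regime}\label{sec:short}
Let $\frac43-\frac23\delta<\alpha\leq\frac43$, and set $\omega:=2-\alpha-\delta$. Then
\begin{equation}\label{eq:omega}
 1-\frac\alpha2<\omega<\frac\alpha2,\qquad K(s)\les s^{-\omega},
\end{equation}
where the last bound is Theorem \ref{thm:pc}. Constants may again depend on $\alpha$ and $\|u_0\|_\Sigma$.

\subsection{Global bounds}
\begin{lemma}\label{lem:bounded}
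We have $\sup_{t\geq1}\|Gu(t)\|_{L^2}\les1$.
\end{lemma}

\begin{proof}
By approximation, we may assume that the solution is regular. Sobolev's inequality gives $\|m\|_{L^3}+\|j\|_{L^{3/2}}\les K$. By the continuity equation and Bernstein's inequality, $\|\partial_sP_Nm\|_{L^3}\les N^2K$. We use the first bound for $s\geq N^{-2}$ and integrate the second on $[s,N^{-2}]$ otherwise. This gives
\[
 \|P_Nm(s)\|_{L^3}\les\min\{N^2,s^{-1}\}^\omega .
\]
The contribution of $P_1m$ to $\nabla\varphi$ is bounded in $L^3$ by the mass. By \eqref{eq:omega},
\[
 \|\nabla\varphi(s)\|_{L^3}\les1+\sum_{N\geq2}N^{\alpha-2}\min\{N^2,s^{-1}\}^\omega\les s^{1-\frac\alpha2-\omega}.
\]
The energy estimate for \eqref{eq:g_pde} now yields
\[
 |K'(s)|=s^{\alpha-2}\Big|\int\nabla\varphi\cdot j\Big|\les s^{-1+\frac\alpha2-\omega}K(s).
\]
The coefficient is integrable on $(0,1]$, and Gr\"onwall's inequality completes the proof.
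\end{proof}

\subsection{Linear scattering}
\begin{proof}[Proof of Theorem \ref{thm:short}]
By Lemma \ref{lem:bounded}, $g$ is bounded in $H^1$. This gives \eqref{eq:decay} for $2\leq p\leq6$. It also shows that $m$ is bounded in $L^1\cap L^3$, so that
\[
 \|\phi(t)\|_{L^\infty}+\|\nabla\phi(t)\|_{L^3}=t^{-\alpha}\big(\|\varphi(t)\|_{L^\infty}+\|\nabla\varphi(t)\|_{L^3}\big)\les t^{-\alpha}.
\]
We have $G(\phi u)=\phi\,Gu+it(\nabla\phi)u$ and $t\|u\|_{L^6}\les1$. Conservation of energy bounds $\|u\|_{H^1}$. Therefore,
\[
 \big\|\partial_t\big(e^{-it\Delta/2}u\big)\big\|_\Sigma\les\|\phi u\|_{H^1}+\|G(\phi u)\|_{L^2}\les t^{-\alpha}.
\]
Since $\alpha>1$, integration from $t$ to infinity proves the theorem.
\end{proof}

\end{document}
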